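\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Aff}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\GG}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\un}{\mathbf 1}
\newcommand{\h}{\mathrm h}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\uDM}{\underline{\mathrm{DM}}}
\newcommand{\uDMe}{\underline{\mathrm{DM}}^{\mathit{eff}}}
\newcommand{\Der}{\mathrm D}
\newcommand{\derR}{\mathbf R}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
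\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title{Rigidity for all $\h$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine Voevodsky's triangulated category of $\h$-motives with torsion coefficients over any noetherian scheme. It is the derived category of sheaves on a small site built from the valuations of the base. The rigidity theorem of Cisinski and D\'eglise is the part of this statement which concerns motives of smooth schemes. The stalks of the motive of an arbitrary scheme are given by Suslin homology over valuation rings, whose dual we identify with the cohomology of nearby cycles. For arbitrary coefficients, over a base of finite dimension, we prove that Voevodsky's category is generated by the schemes which are smooth over a generically finite base. We also compute the morphisms between motives of quasi-projective schemes in terms of the six operations on \'etale motives.
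\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Voevodsky attached in \cite{Voe96} a triangulated category of motives to any noetherian scheme $S$. One starts from the sheaves for the $\h$-topology on \emph{all} $S$-schemes of finite type, and one contracts the affine line. Every such scheme, however singular, thus has a motive. Following \cite{CD16}, we write $\uDMe_\h(S,R)$ for this category with coefficients in a ring $R$, and $\uDM_\h(S,R)$ for its stabilization with respect to the Tate object.

Suppose that $R$ is killed by an integer $n$ which is invertible on $S$. Over a field, the rigidity theorem of Suslin and Voevodsky \cite{SV96,Voe96} identifies these motives with complexes of Galois modules. Cisinski and D\'eglise obtained a relative version by passing to the localizing subcategory $\DM_\h(S,R)$ generated by the twisted motives of \emph{smooth} $S$-schemes. They prove that
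$$\Der(S_\et,R)\simeq\DM_\h(S,R)\,;$$
see \cite[Th.~4.5.2, Cor.~4.5.4 and 5.5.4]{CD16}. Ayoub proved the analogue without transfers \cite{Ayo14}. Bachmann, and then Bachmann and Hoyois, extended it to spectra and to arbitrary bases \cite{Bac21,BH21}. Recent developments include a pro-\'etale version \cite{RTW26} and the comparison of \'etale motives with and without transfers for all coefficients \cite{Zha25}.

All of these results deal with the smooth part of the theory. This is a real restriction once $S$ has positive dimension, since the motive of a non-isolated closed point does not belong to $\DM_\h(S,R)$. As far as we know, the whole of $\uDM_\h(S,R)$ had not been described.

We prove here a rigidity theorem for the whole category. The small \'etale site is replaced by the \emph{valuative site} $S_\val$. Its basic objects are the domains $\{|f_1|\le|g_1|,\dots,|f_r|\le|g_r|\}$ in quasi-finite $S$-schemes.

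\begin{thmi}[see Th.~\ref{thm:main} and Cor.~\ref{cor:equiv}]
Let $S$ be a quasi-compact and quasi-separated $\ZZ[1/n]$-scheme and $R$ a $\ZZ/n\ZZ$-algebra. Let $K$ be a complex of $\h$-sheaves of $R$-modules on the $S$-schemes of finite presentation. Assume that $S$ is noetherian or that $K$ is bounded below. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $K$ is $\Aff^1$-local;
\item[(ii)] the cohomology sheaves of $K$ are homotopy invariant;
\item[(iii)] $K(V)\to K(W)$ is a quasi-isomorphism for every faithfully flat extension $V\to W$ of valuation rings over $S$ with algebraically closed fields of fractions;
\item[(iv)] $K$ comes from $S_\val$.
\end{enumerate}
For $S$ noetherian, there are equivalences of symmetric monoidal triangulated categories
$$\Der(S_\val,R)\simeq\uDMe_\h(S,R)\simeq\uDM_\h(S,R)\,.$$
\end{thmi}

For instance, over a valuation ring of rank one with algebraically closed field of fractions, a sheaf on $S_\val$ is a diagram of modules $F_\eta\leftarrow F_v\to F_s$. \'Etale sheaves are the diagrams whose second arrow is invertible. For the motive of a scheme $X$, the outer terms are the homology of the two fibres. The middle term is the homology of the nearby cycles, and it is new information when $X$ is singular.

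The proof does not use the rigidity theorem of \cite{CD16}, and gives back the equivalence $\Der(S_\et,R)\simeq\DM_\h(S,R)$. It also gives the following results.
\begin{itemize}
\item \emph{Suslin homology.} Over a noetherian base, the $\Aff^1$-localization of an $\h$-sheaf of $R$-modules is its Suslin complex (Cor.~\ref{cor:suslin}). Let $X$ be of finite presentation over a valuation ring $V$ of finite rank with algebraically closed field of fractions, and let $X_s$ be its closed fibre. Then
$$\Hom\big(H_q^{\mathrm{Sus}}(X/V,\ZZ/n\ZZ),\ZZ/n\ZZ\big)\simeq H^q_\et\big(X_s,\derR\psi(\ZZ/n\ZZ)\big)$$
(Th.~\ref{thm:nearby}). When $V$ is a field, this is the comparison theorem of \cite{SV96}.
\item \emph{Generators, for any ring $R$.} If $S$ is noetherian of finite dimension, $\uDMe_\h(S,R)$ is generated by the schemes which are smooth over a generically finite $S$-scheme (Th.~\ref{thm:generators}). This is the form that rigidity takes with integral coefficients.
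\item \emph{Morphisms, for any ring $R$.} For the same $S$, for $f:X\to S$ quasi-projective, and for any $T$ of finite type over $S$,
$$\Hom_{\uDM_\h(S,R)}\big(M(T),M(X)(m)[q]\big)\simeq\Hom_{\DM_\h(T,R)}\big(\un,f_{T!}f_T^!\un(m)[q]\big)$$
(Th.~\ref{thm:hom}). The twists of these $M(X)$ generate the category.
\end{itemize}
We do not treat unbounded complexes over non-noetherian schemes. For coefficients which are not torsion, we obtain generators and morphisms, but no small model of the category.

Several ideas come from earlier work. The treatment of smooth curves by divisibility in relative Picard groups is that of Suslin, Gabber, and Suslin and Voevodsky \cite{Sus83,Gab92,SV96}. Over a valuation ring smooth curves are not enough, and we deal with nodes, which suffice by the theorems of de~Jong and Temkin \cite{dJ96,Tem10}. The valuative site is an \'etale form of one of the valuation spectra of \cite{HK94}. Rigidity is known for rigid analytic and Berkovich motives \cite{BV21,AGV22,Sch24}, and our results may be read as algebraic counterparts which treat all valuations of $S$ together. In particular, Proposition~\ref{prop:sub}(a) is analogous to the comparison of algebraic and analytic nearby cycles in \cite[\S3.8]{AGV22}. Over a field, the formula $M(X)=f_!f^!\un$ is familiar; see \cite{CD15} for the cdh-topology.

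Section~\ref{sec1} introduces the valuative site. Section~\ref{sec2} proves that homotopy invariance implies condition (iii). Section~\ref{sec3} proves the converse by comparison with \'etale cohomology, and computes Suslin homology. The main theorem is proved in Section~\ref{sec4}, and Section~\ref{sec5} is about arbitrary coefficients.

\section*{Conventions}

All schemes are quasi-compact and quasi-separated. We write $\mathscr S_S$ for the category of $S$-schemes of finite presentation. \textbf{In Sections \ref{sec1} to \ref{sec4}, $R$ is a commutative $\ZZ/n\ZZ$-algebra, and $n$ is invertible on all schemes unless we say otherwise.}

The free $\h$-sheaf of $R$-modules on $X$ is $R(X)$, and $M(X)$ is its image in a category of motives. A presheaf $F$ is \emph{homotopy invariant} if $F(Y)\simeq F(\Aff^1_Y)$ for all $Y$ in $\mathscr S_S$. A complex $K$ is \emph{$\Aff^1$-local} if all the presheaves $H^q_\h(-,K)$ are homotopy invariant. We identify $\uDMe_\h(S,R)$ with the category of $\Aff^1$-local complexes. A scheme is \emph{quasi-projective} over $S$ if it is a locally closed subscheme of some $\PP^d_S$.

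\section{The valuative site}\label{sec1}

\subsection{Points of the $\h$-topology}

\begin{num}
A ring is \emph{$\h$-local} if it is a valuation ring, possibly a field, whose field of fractions is algebraically closed. Such a ring is strictly henselian. Its nonzero localizations and its quotients by prime ideals are again $\h$-local. An \emph{extension} is an injective local homomorphism of $\h$-local rings.

An \emph{$\h$-point} of $S$ is a morphism $\Spec V\to S$ with $V$ $\h$-local; we denote it by $V$. Let $s\in S$ be the image of the generic point. The elements of $V$ which are algebraic over $\kappa(s)$ form an $\h$-point $V_0$ of $S$, the \emph{algebraic part} of $V$, and $V_0\to V$ is an extension. The prolongations of a valuation to an algebraic closure are conjugate. Hence, for $S$ affine, $V_0$ only depends, up to isomorphism, on $s$ and $V\cap\kappa(s)$. If $S$ is noetherian, $V_0$ has finite rank.
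\end{num}

\begin{lm}\label{lm:section}
Let $V\to W$ be an extension. A $V$-scheme of finite presentation which has a $W$-point has a $V$-point.
\end{lm}

\begin{proof}
We may assume that the scheme is affine, and replace its ring by the image in $W$. This image is finitely generated and faithfully flat over $V$, hence finitely presented \cite[I, 3.4.7]{RG71}. By \cite[17.16.2]{EGA4}, and because $V$ is henselian, it maps to a nonzero finite flat $V$-algebra. Such an algebra has a point in $\Frac V$, hence in $V$.
\end{proof}

\begin{num}\label{num:points}
An \emph{$\h$-cover} in $\mathscr S_S$ is a finite family $\{Y_i\to Y\}$ such that each $\h$-point of $Y$ lifts to some $Y_i$. We use three standard facts.
\begin{enumerate}
\item[(a)] This topology is generated by Zariski covers and proper surjections, and it is Voevodsky's when $S$ is noetherian \cite{Ryd10}.
\item[(b)] For a presheaf $F$ and an $\h$-point $V$, set $F(V)=\varinjlim F(Y)$, the colimit being over the maps from $\Spec V$ to objects of $\mathscr S_S$. These functors are not affected by sheafification, and they form a conservative family of points of the topos \cite{GL01,GK15}.

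Indeed, suppose that no finite subfamily of $\{Y_i\to Y\}$ is a cover, with $Y$ affine. For each finite subfamily, choose an $\h$-point which does not lift to it. A suitable ultraproduct of these is an $\h$-point which lifts to no $Y_i$.
\item[(c)] For any $S$-scheme $X$, we write $\derR\Gamma_\h(X,K)$ for the cohomology of the pullback of $K$ to $\mathscr S_X$. For $K$ bounded below, it turns cofiltered limits with affine transition maps into colimits \cite[VI, 8.7]{SGA4}. Thus it only depends on $X_{\mathrm{red}}$. For any $g:X\to S$ and any bounded below $K$ over $X$, we get
$$(\derR g_*K)(V)=\derR\Gamma_\h(X\times_S\Spec V,K)\,.$$
\end{enumerate}
\end{num}

\subsection{Rational domains and rigid sheaves}

\begin{df}
The \emph{valuative site} $S_\val$ is the full subcategory of $\h$-sheaves of sets whose objects are the images of the morphisms $Y\to Q$ of $\mathscr S_S$ with $Q$ quasi-finite over $S$. Its covers are the jointly epimorphic families.

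A sheaf $F$ on $\mathscr S_S$ is \emph{rigid} if $F(V)\to F(W)$ is bijective for every extension of $\h$-points of $S$. A complex is rigid if its cohomology sheaves are.
\end{df}

In other words, the objects of $S_\val$ are the quasi-compact subsheaves of quasi-finite schemes. They are stable under finite limits. If $Q=\Spec A$ and $f_1,g_1,\dots,f_r,g_r\in A$, the \emph{rational domain} $\{|f_i|\le|g_i|\}$ is the image of
$$\Spec A[x_1,\dots,x_r]/(g_ix_i-f_i)\to Q\,.$$
Its $\h$-points are the maps $A\to V$ such that $f_i\in g_iV$ for all $i$.

\begin{lm}\label{lm:rational}
The image of a morphism of finite presentation $Y\to Q=\Spec A$ is a finite union of rational domains.
\end{lm}

\begin{proof}
By quasi-compactness, it is enough to show that an $\h$-point $V$ of the image lies in a rational domain contained in the image. Suppose not. An ultraproduct gives an $\h$-point $V'$ of $Q$ which lies in every rational domain containing $V$, and which does not lift to $Y$. For $f,g\in A$, the relation $f\in gV$ then implies $f\in gV'$.

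Let $\mathfrak q=\ker(A\to V')$. Any element of $\mathfrak qV$ is a multiple of a single element of $\mathfrak q$. Hence $\mathfrak p=\sqrt{\mathfrak qV}$ is a prime ideal lying over $\mathfrak q$. Moreover $(V/\mathfrak p)\cap\kappa(\mathfrak q)$ is contained in $V'\cap\kappa(\mathfrak q)$, so the second ring is a localization of the first. Therefore some localization $V_1$ of $V/\mathfrak p$ induces on $\kappa(\mathfrak q)$ the same valuation ring as $V'$. The point $V_1$ lifts to $Y$, and so does its algebraic part by Lemma~\ref{lm:section}. This algebraic part is isomorphic to that of $V'$. So $V'$ lifts, a contradiction.
\end{proof}

\begin{num}\label{num:beta}
The inclusion of $S_\val$ in the category of $\h$-sheaves defines a morphism of topoi $\beta$, with $\beta_*F(U)=\Hom(U,F)$. A family in $S_\val$ is a cover as soon as it is surjective on $\h$-points. Hence the exact functor $\beta^*$ is conservative. Quasi-finite schemes are rigid, and so are the objects of $S_\val$ by Lemma~\ref{lm:section}. Taking colimits, we see that $\beta^*$ has rigid values.

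We write $\alpha$ for the analogous morphism to the small \'etale site.
\end{num}

\subsection{Cohomological dimension}

The next statement is only needed for unbounded complexes.

\begin{prop}\label{prop:cd}
Let $S$ be noetherian, and let $V$ be an $\h$-point of finite transcendence degree over its algebraic part. The two functors
$$F\mapsto\uHom(R(\Aff^1),F)(V)\qquad\text{and}\qquad F\mapsto(\beta^*\beta_*F)(V)$$
on $\h$-sheaves of $R$-modules have finite cohomological dimension.
\end{prop}

\begin{proof}
Let $A$ be the strict henselization of $S$ at the centre of $V$. Its residue fields have uniformly bounded cohomological dimension, by a theorem of Gabber \cite[Th.~1.1.5]{CD16}. Goodwillie and Lichtenbaum \cite{GL01} bound the $\h$-cohomological dimension of a separated noetherian scheme in terms of its Krull dimension and of the cohomological dimensions of its residue fields. By the dimension inequality, we get for each $r$ a bound $c(r)$ which is valid for all affine $A$-schemes of finite type whose generic points have transcendence degree at most $r$ over their images.

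The derived functors of the first functor are the groups $H^q_\h(\Aff^1_V,F)$. As $V$ is the union of its finitely generated $A$-subalgebras, they vanish for large $q$.

For the second functor, by Lemma~\ref{lm:rational} and \ref{num:points}(c), it suffices to show that a rational domain $U=\{|f_i|\le|g_i|\}$ in an affine quasi-finite $A$-scheme $Q$ has cohomological dimension at most $c(\dim A)+1$. We argue by noetherian induction on $Q$, which we may take to be reduced. Choose a nonempty open subscheme $Q^0$, with complement $Z$, on which each $g_i$ is zero or invertible. Inside $Q^0$, consider the locus where $f_i=0$ for the indices of the first kind. Let $Y$ be the closure, in an affine space over $Q$, of the graph on this locus of the functions $f_i/g_i$ for the other indices. Then $Y$ maps to $U$, and each $\h$-point of $U$ which is not in $Z$ lifts uniquely to $Y$. This gives an exact sequence
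$$0\to R(U\cap Z)\to R(U)\to R(Y)/R(Y_Z)\to0\,,$$
and the bound follows.
\end{proof}

\begin{num}\label{num:truncate}
The $\h$-points of the proposition form a conservative family, because any $\h$-point is a filtered union of them. The derived functor of a functor of finite cohomological dimension, applied to $K$, has in each degree the same cohomology as when applied to $\tau^{\ge a}K$ for $a\ll0$ \cite[Tag 07K7]{Stacks}.
\end{num}

\section{Homotopy invariant presheaves}\label{sec2}

\subsection{Traces}

\begin{num}
Let $Z\to Y$ be finite locally free of degree $d$. Recall that sections $z_1,\dots,z_d$ form a \emph{full set} if the norm of any function $\varphi$ on $Z$ is $\prod z_i^*\varphi$, and if this remains true after any base change. This is a finitely presented condition on $Y$. Over an $\h$-local ring, the points of the generic fibre, counted with their multiplicities, give a full set of sections.
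\end{num}

\begin{df}
A \emph{presheaf with traces} is a presheaf $F$ of $R$-modules on $\mathscr S_S$, with linear maps $\Tr_{Z/Y}:F(Z)\to F(Y)$ for $Z\to Y$ finite locally free. We require that they commute with base change, and that $\Tr_{Z/Y}=\sum z_i^*$ for any full set of sections.
\end{df}

\begin{num}\label{num:traces}
Given $Z\to Y$, full sets of sections exist $\h$-locally on $Y$, by \ref{num:points}(b). The sums $\sum[z_i]$ agree at all $\h$-points, so they glue to a morphism of sheaves $\ZZ(Y)\to\ZZ(Z)$. Its composite with $\ZZ(Z)\to\ZZ(Y)$ is multiplication by $d$. Thus $H^q_\h(-,K)$ has traces for every complex of $\h$-sheaves $K$; in particular every $\h$-sheaf has traces. Over a noetherian base, the transfers of \cite{SV00} also give traces.

If $F$ has traces, the homology presheaves of its Suslin complex
$$C_*F=F(-\times\Delta^\bullet)$$
have traces and are homotopy invariant. The map $F\to C_*F$ is an $\Aff^1$-equivalence, since each $F\to F(-\times\Delta^m)$ is an $\Aff^1$-homotopy equivalence.

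We extend presheaves to affine $S$-schemes which are not of finite presentation by taking colimits. This preserves traces and homotopy invariance. For the rest of this section, $F$ is a homotopy invariant presheaf with traces.
\end{num}

\subsection{Sections of nodal curves}

Let $W$ be an $\h$-point of $S$.

\begin{lm}\label{lm:smooth}
Let $E$ be a smooth affine curve over $W$ with connected closed fibre. Any two sections $x,y$ of $E$ induce the same map $F(E)\to F(W)$.
\end{lm}

\begin{proof}
We shall find divisors $P,P'\subset E$, finite and flat over $W$, and a divisor $H\subset E\times\Aff^1$, finite and flat over $\Aff^1_W$, with fibres
$$H_0=x+nP',\qquad H_1=y+nP\,.$$
Given $\sigma\in F(E)$, the trace of $\sigma|_H$ then has the values $x^*\sigma$ at $0$ and $y^*\sigma$ at $1$. These are equal by homotopy invariance.

To construct the divisors, we descend $(E,x,y)$ along a local homomorphism $A\to W$, where $A$ is noetherian and strictly henselian with residue field $k$. Choose a projective $A$-scheme $\bar E$ which contains $E$ as an open subscheme. The section $x$ is a Cartier divisor on $\bar E$. The maps
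$$H^1(\bar E,\cO((m-1)x))\to H^1(\bar E,\cO(mx))$$
are surjective, hence bijective for large $m$. For such an $m$, the bundle $\cO(mx)$ has a section which is invertible along $x$. We get a morphism $\varphi:\bar E\to\PP^1_A$ with $\varphi^*(\infty)=mx$.

Let $\bar E\to E^c\to\PP^1_A$ be its Stein factorization, and let $E^0\subset E$ be the open set where $\varphi$ is quasi-finite. As $\varphi$ is not constant on the irreducible curve $E_k$, the set $E^0$ contains $E_k$, and thus $x$ and $y$. By Zariski's main theorem, $E^0$ is an open subscheme of $E^c$. Let $j$ be its inclusion and $D$ its complement. The divisor $x$ is ample on $E^c$.

Let $\Pic(E^c,D)$ be the group of line bundles on $E^c$ with a trivialization on $D$. The Kummer sequence and proper base change give
$$\Pic(E^c,D)/n\hookrightarrow H^2_\et(E^c,j_!\mu_n)=H^2_c(E_k,\mu_n)=\ZZ/n\ZZ\,,$$
and both $x$ and $y$ have class $1$. So $\cO(x-y)\simeq L^{\otimes n}$ in $\Pic(E^c,D)$ for some $L$. For large $m$, the trivialization of $L(mx)$ on $D$ extends to a global section. Its zero scheme $P$ is proper over $A$ and lies in the smooth affine curve $E$, so it is finite and flat. Put $P'=mx$.

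The divisors $x+nP'$ and $y+nP$ are now the zero schemes of two sections $s_0,s_1$ of one line bundle, which agree and are invertible on $D$. Let $H$ be the zero scheme of $(1-t)s_0+ts_1$. It avoids $D$, so it is finite and flat over $\Aff^1_A$ for the same reason as $P$.
\end{proof}

\begin{lm}\label{lm:node}
Let $a\neq0$ belong to the maximal ideal of $W$, and put $N=\Spec W[u,v]/(uv-a)$. Let $C$ be affine and \'etale over $N$, and let $c\in C$ lie over the origin of the closed fibre. Any two sections of $C$ which pass through $c$ induce the same map $F(C)\to F(W)$.
\end{lm}

\begin{proof}
These sections correspond, by the value of $u$, to the elements of the annulus $\Lambda=\{\lambda\in W:|a|<|\lambda|<1\}$. Fix $\sigma\in F(C)$, and let $\phi(\lambda)\in F(W)$ be its value at $\lambda$. We claim that
\begin{equation}\label{eq:node}
\lambda_1\lambda_2=\mu_1\mu_2\quad\Longrightarrow\quad\phi(\lambda_1)+\phi(\lambda_2)=\phi(\mu_1)+\phi(\mu_2)\,.
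\end{equation}
Let $e$ be the common product. Exchanging $u$ and $v$ replaces $e$ by $a^2/e$, so we may assume that $e$ divides $a$. Put
$$s=(1-t)(\lambda_1+\lambda_2)+t(\mu_1+\mu_2),\qquad H=\Spec W[t,u]/(u^2-su+e)\,.$$
The scheme $H$ is finite and flat over $\Aff^1_W$, and $v=(a/e)(s-u)$ defines a morphism $H\to N$. Its restriction to the closed fibre has the origin as its image, so it lifts to a morphism to $C$ with image $c$.

This lift extends to the base change of $H$ to the henselization of $\Aff^1_W$ along its closed fibre, because a finite extension of a henselian pair is henselian. Hence it extends to $H_E=H\times_{\Aff^1}E$, for some affine \'etale $E\to\Aff^1_W$ which is an isomorphism on closed fibres. The sections $t=0$ and $t=1$ lift to $E$. The values of $\Tr_{H_E/E}(\sigma)$ at these sections are the two sides of \eqref{eq:node}. They agree by Lemma~\ref{lm:smooth}.

Now let $\lambda,\mu\in\Lambda$, and choose $q$ with $q^n=\mu/\lambda$. The elements $\lambda q^i$, for $0\le i\le n$, belong to $\Lambda$. By \eqref{eq:node}, the difference $\phi(\lambda q^{i+1})-\phi(\lambda q^i)$ does not depend on $i$. Hence $\phi(\mu)-\phi(\lambda)$ is a multiple of $n$, and vanishes.
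\end{proof}

\subsection{Invariance under extensions}

\begin{num}\label{num:temkin}
We use the following form of semistable reduction \cite[Th.~1.5]{Tem10}. Let $T$ be an integral scheme. Let $C\to T$ be separated, flat, of finite presentation and of pure relative dimension one, with smooth generic fibre. There are an alteration $T'\to T$ and a proper morphism $C'\to C\times_TT'$, invertible on generic fibres, such that $C'$ is a nodal curve over $T'$. If $T$ is $\h$-local, alterations have sections, and we can take $T'=T$.
\end{num}

\begin{thm}\label{thm:invariance}
Let $F$ be a homotopy invariant presheaf with traces. Then $F(V)\to F(W)$ is bijective for every extension of $\h$-points $V\to W$.
\end{thm}

\begin{proof}
Injectivity follows from Lemma~\ref{lm:section}. For surjectivity, taking filtered unions and towers, we may assume that $W$ has transcendence degree one over $V$.

An element of $F(W)$ comes from a finitely generated $V$-subalgebra of $W$, which we may take to define a flat curve. We enlarge this algebra so that its generic fibre is normal, hence smooth. By \ref{num:temkin} and the valuative criterion of properness, our element has the form $w^*\sigma$. Here $C$ is an affine nodal curve over $V$ with smooth generic fibre, $\sigma\in F(C)$ and $w\in C(W)$. The centre $c$ of $w$ lies in the closed fibre.

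Suppose that $C$ is smooth at $c$. We shrink $C$ so that it is smooth with connected closed fibre, and choose any $x\in C(V)$. Lemma~\ref{lm:smooth}, applied to $C_W$, shows that $w^*\sigma$ is the image of $x^*\sigma\in F(V)$.

Suppose that $c$ is a node. As $W$ is henselian, we may replace $C$ by an affine \'etale neighbourhood of $c$. We may thus assume that $C$ is \'etale over $\Spec V[u,v]/(uv-a)$, with $a$ nonzero and not invertible. Let $x\in C(V)$ be the section through $c$ given by $u=\sqrt a$. We conclude in the same way with Lemma~\ref{lm:node}.
\end{proof}

\begin{cor}\label{cor:localrigid}
Every $\Aff^1$-local complex is rigid. So is the sheafification of $C_*F$, for every presheaf with traces $F$.
\end{cor}

\begin{proof}
Apply the theorem to the presheaves of \ref{num:traces}.
\end{proof}

\section{Cohomology of rigid sheaves}\label{sec3}

\subsection{Comparison with \'etale cohomology}

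\begin{num}
Let $N$ be an $R$-module. For a locally closed subscheme $T\subset S$ of finite presentation, put $N_T=N\otimes_RR(T)$. This is a rigid subsheaf of the constant sheaf $N$. Its stalk at $V$ is $N$ if $V$ factors through $T$, and zero otherwise.

Fix a closed subscheme $Z$ of finite presentation, with complementary open immersion $j$, and a quasi-compact open immersion $u:O\to S$. We put
$$\Psi_{Z,O}(N)=N/(N_Z+N_O)\,.$$
A nonempty quasi-compact open subscheme of an $\h$-local scheme is $\h$-local. By \ref{num:points}(c), we therefore have an isomorphism of complexes of $\h$-sheaves
\begin{equation}\label{eq:jstar}
N/N_Z\simeq\derR j_*N\,.
\end{equation}
\end{num}

\begin{lm}\label{lm:etale}
The complex $\derR\alpha_*N_{Z\cap O}$ vanishes on $S-O$. For any $S$-scheme $X$, if $j_X$ is the base change of $j$, there is a natural isomorphism
$$\derR\Gamma_\h(X,\Psi_{Z,O}(N))\simeq\derR\Gamma_\et\big(X-X_O,(\derR j_{X*}N)|_{X-X_O}\big)\,.$$
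\end{lm}

\begin{proof}
Consider the four complexes $N$, $\derR j_*N$, $u_!u^*N$ and $u_!u^*\derR j_*N$ on the big \'etale site $\mathscr S_S$. On the small site of each object, they restrict to the complexes given by the same formulas.

Proper surjections are of universal cohomological descent for torsion sheaves \cite[Vbis, 4.3.2]{SGA4}. The functor $\derR j_*$ commutes with direct images. The exact functor $u_!u^*$ commutes with proper direct images, by proper base change. So the four complexes satisfy descent for proper surjections. Being bounded below, they satisfy $\h$-descent, by \ref{num:points}(a) and \cite[Vbis, 3.3]{SGA4}. That is, their \'etale cohomology is the $\h$-cohomology of their sheafifications.

Evaluating at $\h$-points, we find that these sheafifications are $N$, $N/N_Z$, $N_O$ and $N_O/N_{Z\cap O}$. Both assertions follow by taking cones, the second one after replacing $S$ by $X$.
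\end{proof}

\subsection{Rigid sheaves over a valuation ring}

\begin{num}\label{num:intervals}
Let $W$ be $\h$-local. Cut the totally ordered set $\Spec W$ into finitely many constructible intervals. Let $\cP$ be the finite ordered set of nonempty unions of consecutive pieces. Each $T\in\cP$ has the form $\Spec W[1/b]/(a)$. The scheme $T_{\mathrm{red}}$ is $\h$-local, so $F\mapsto F(T)$ is a stalk functor.

For an $\h$-point $V$ of $\Spec W$, let $T(V)$ be the smallest member of $\cP$ which contains its image. A presheaf $\Phi$ of $R$-modules on $\cP$ defines a rigid sheaf $\Phi^\h=\Phi\otimes_{\cP}R(-)$, whose stalk at $V$ is $\Phi(T(V))$. The functor $\Phi\mapsto\Phi^\h$ is exact.

For $T\in\cP$, consider the presheaf with value $N$ on the members which contain $T$, and zero on the others. We write $\Psi_T(N)$ for the associated sheaf. It equals $\Psi_{Z,O}(N)$, where $Z$ consists of the pieces more special than the most generic piece of $T$, and $O$ of the pieces more generic than its most special piece.

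The algebraic part of any $V$ has the form $W_{\mathfrak q}/\mathfrak p$. Its spectrum is the limit of the schemes $\Spec W[1/b]/(a)$ with $a\in\mathfrak p$ and $b\notin\mathfrak q$. Looking at stalks, we get, for every rigid sheaf $F$ over $W$,
\begin{equation}\label{eq:colim}
F\simeq\varinjlim_{\cP}\,(F|_{\cP})^\h\,.
\end{equation}
We say that a $W$-scheme $X$ is \emph{acyclic for $F$} if $F(W)\simeq\derR\Gamma_\h(X,F)$.
\end{num}

\begin{lm}\label{lm:devissage}
If $X$ is acyclic for all the sheaves $\Psi_T(N)$, then it is acyclic for every rigid sheaf. If $W$ has finite rank, it is enough to consider the partition of $\Spec W$ into points.
\end{lm}

\begin{proof}
The presheaf which defines $\Psi_T(N)$ is the value at $N$ of the right adjoint of evaluation at $T$. Hence any $\Phi^\h$ has a right resolution by finite sums of sheaves $\Psi_T(N)$. We conclude with \eqref{eq:colim}, as cohomology commutes with filtered colimits.
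\end{proof}

\begin{prop}\label{prop:rigidlocal}
Let $K$ be a rigid complex over $S$. If $K$ is bounded below, or if $S$ is noetherian, then $K$ is $\Aff^1$-local.
\end{prop}

\begin{proof}
We must show that $K\to\derR\uHom(R(\Aff^1),K)$ is invertible on stalks. By \ref{num:truncate}, we may assume that $K$ is bounded below, and then that it is a sheaf. The assertion is now that $\Aff^1_W$ is acyclic for rigid sheaves, for every $\h$-point $W$. By Lemma~\ref{lm:devissage}, it suffices to treat $\Psi_{Z,O}(N)$. This case follows from Lemma~\ref{lm:etale}, smooth base change, and the homotopy invariance of \'etale cohomology.
\end{proof}

\subsection{Suslin homology and nearby cycles}

\begin{num}\label{num:delta}
Let $W$ be $\h$-local of finite rank, and use the partition into points. Put $\delta(N)=\Psi_{\Spec W}(N)$. Let $X$ be a $W$-scheme, with generic fibre $j:X_\eta\to X$ and closed fibre $i:X_s\to X$. Let $\derR\psi N=i^*\derR j_*N$ be the complex of nearby cycles. By Lemma~\ref{lm:etale},
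$$\derR\Gamma_\h(X,\delta(N))\simeq\derR\Gamma_\et(X_s,\derR\psi N)\,.$$
We denote this complex by $\derR\Gamma_\psi(X/W,N)$. It does not change if we replace $X$ by the reduced closure of $X_\eta$.

Let $k:T\to\Spec W$ be an interval, with $T_{\mathrm{red}}=\Spec W'$. For an $\h$-point $V$ of $\Spec W$, the reduced preimage of $T$ in $\Spec V$ is either empty, or $\h$-local with image $T\cap T(V)$. By \ref{num:points}(c), this implies that $\Psi_T(N)\simeq\derR k_*k^*\Psi_T(N)$. Therefore
\begin{equation}\label{eq:interval}
\derR\Gamma_\h(X,\Psi_T(N))\simeq\derR\Gamma_\psi(X_{W'}/W',N)\,.
\end{equation}

For $X$ of finite presentation, we write $H_q^{\mathrm{Sus}}(X/W,R)$ for the homology of $C_*R(X)(W)$. See Corollary~\ref{cor:suslin} for the comparison with relative cycles.
\end{num}

\begin{thm}\label{thm:nearby}
Let $X$ be of finite presentation over an $\h$-local ring $W$ of finite rank. There is an isomorphism, natural in $X$ and in the $R$-module $N$,
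$$\derR\Hom_R\big(C_*R(X)(W),N\big)\simeq\derR\Gamma_\et(X_s,\derR\psi N)\,.$$
\end{thm}

\begin{proof}
For a rigid complex $K$ over $W$, taking the stalk at $W$ gives a map
\begin{equation}\label{eq:stalk}
\derR\Hom(K,\delta(N))\to\derR\Hom_R(K(W),N)\,.
\end{equation}
It is invertible for $K=R(T)$ with $T$ an interval: both sides are $N$ if $T=\Spec W$, and zero otherwise. The objects $R(T)$ are compact, since they corepresent stalk functors. A rigid complex which is right orthogonal to them vanishes, by \eqref{eq:colim}. So they generate the localizing subcategory of rigid complexes, and \eqref{eq:stalk} is always invertible.

Take $K=C_*R(X)$, which is rigid by Corollary~\ref{cor:localrigid}. The sheaf $\delta(N)$ is $\Aff^1$-local by Proposition~\ref{prop:rigidlocal}. The source of \eqref{eq:stalk} is therefore $\derR\Gamma_\h(X,\delta(N))$.
\end{proof}

For $R=N=\ZZ/n\ZZ$, we get the formula of the introduction. We also recover the known invariance of nearby cycles under extensions (see \cite[\S4.2]{Hub96}).

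\begin{cor}\label{cor:huber}
Let $W_0\to W$ be an extension of $\h$-local rings of finite rank. For affine $W_0$-schemes $X$, there are isomorphisms $H^q_\psi(X/W_0,N)\simeq H^q_\psi(X_W/W,N)$, natural in $X$.
\end{cor}

\begin{proof}
If $X$ is of finite presentation, this follows from the theorem, because $C_*R(X)$ is rigid. Then pass to the limit.
\end{proof}

\section{The rigidity theorem}\label{sec4}

\subsection{Descent to the valuative site}

It remains to see that rigid complexes come from $S_\val$. This rests on the following acyclicity statement.

\begin{prop}\label{prop:acyclic}
Let $V$ be $\h$-local, and let $B\subset V$ be a subring which is integrally closed in $\Frac V$. Let $V\to W$ be any homomorphism to an $\h$-local ring. Then $\Spec(W\otimes_BV)$ is acyclic for every rigid sheaf over $W$.
\end{prop}

\begin{proof}
\emph{First step: reduction to nearby cycles.} By Lemma~\ref{lm:devissage}, it is enough to consider a sheaf $\Psi_{Z,O}(N)$, which is defined by two elements of $W$. Intersect $B$, $V$ and $W$ with algebraically closed subfields of finite transcendence degree, chosen compatibly with $V\to W$. This writes our data as a filtered union of data of the same kind with valuation rings of finite rank. By \ref{num:points}(c), we may thus assume that $W$ has finite rank.

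We apply Lemma~\ref{lm:devissage} again, together with \eqref{eq:interval}. Each $W'$ is again an $\h$-local $V$-algebra. So it suffices to prove that $N\to\derR\Gamma_\psi(W\otimes_BV/W,N)$ is invertible.

\emph{Second step: the computation.} Let $\mathfrak q=\ker(B\to W)$. Monic polynomials over $B$ split, so the field $\kappa(\mathfrak q)$ is algebraically closed. Hence $W_0=W\cap\kappa(\mathfrak q)$ is $\h$-local, and $W_0\to W$ is an extension. By Corollary~\ref{cor:huber}, it is enough to treat $X=\Spec(W_0\otimes_BV)$ over $W_0$.

The ideal $\mathfrak p=\sqrt{\mathfrak qV}$ is contained in the kernel of $V\to W$. It is therefore a prime ideal lying over $\mathfrak q$. The generic fibre of $X$ is the spectrum of a localization of $V/\mathfrak qV$, so it is irreducible with generic point $\mathfrak p$. Its reduced closure is $\Spec V_1$, where $V_1$ is the image of $W_0\otimes_BV$ in $\kappa(\mathfrak p)$. This ring contains the valuation ring $V/\mathfrak p$, so it is $\h$-local.

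The map $W_0\to V_1$ is injective. It is also local, because $W_0\otimes_BV\to W$ factors through $V_1$ and $W_0\to W$ is local. Thus $V_1$ is an extension of $W_0$, and
$$\derR\Gamma_\psi(X/W_0,N)=\delta(N)(V_1)=N\,.\qedhere$$
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a complex of $\h$-sheaves of $R$-modules over $S$. Assume that $S$ is noetherian or that $K$ is bounded below. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $K$ is $\Aff^1$-local;
\item[(ii)] the cohomology sheaves of $K$ are homotopy invariant;
\item[(iii)] $K$ is rigid;
\item[(iv)] the map $\beta^*\derR\beta_*K\to K$ is invertible.
\end{enumerate}
The functor $\beta^*$ is fully faithful on $\Der^+(S_\val,R)$, and on $\Der(S_\val,R)$ if $S$ is noetherian.
\end{thm}

\begin{proof}
Each of (i) and (ii) implies (iii), by \ref{num:traces} and Theorem~\ref{thm:invariance}. Conversely (iii) implies (i) and (ii), by Proposition~\ref{prop:rigidlocal} applied to $K$ and to its cohomology sheaves. We saw in \ref{num:beta} that (iv) implies (iii).

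Let $K$ be rigid. We check (iv) at an $\h$-point $V$. By \ref{num:truncate}, we may assume that $K$ is bounded below. Consider the cofiltered category of factorizations
$$\Spec V\to Y\to Q\to S\,,$$
with $Y$ and $Q$ affine in $\mathscr S_S$, and $Q$ quasi-finite. Let $U$ be the image of $Y$ in $Q$. These $U$ are cofinal among the neighbourhoods of $V$ in $S_\val$. Indeed, every neighbourhood receives a map from one of them, and two maps out of $U$ which agree at $V$ agree after refining $Y$. We must therefore show that
$$\varinjlim H^q_\h(U,K)\simeq H^q(K(V))\,.$$

The limit of the schemes $Y$ is $\Spec V$. The limit of the schemes $Q$ is $\Spec B$ for some ring $B$. We may refine $Q$ by killing a function which vanishes in $V$, or by adjoining a root of a monic polynomial. So $B$ is a subring of $V$ which is integrally closed in $\Frac V$.

The \v Cech nerve of the epimorphism $Y\to U$ is that of $Y\to Q$. In the colimit, we get a spectral sequence
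$$E_1^{m,q}=H^q_\h(X_m,K)\Longrightarrow\varinjlim H^{m+q}_\h(U,K),\qquad X_m=\Spec V^{\otimes_B(m+1)}\,.$$
The fibre of a face map $X_{m+1}\to X_m$ over an $\h$-point $W$ is $\Spec(W\otimes_BV)$, and $W$ is a $V$-algebra. By Proposition~\ref{prop:acyclic} and \ref{num:points}(c), all face maps induce isomorphisms on cohomology. The cosimplicial groups $E_1^{\bullet,q}$ are thus constant with value $H^q(K(V))$. This proves (iv).

Finally, the counit is invertible on the image of $\beta^*$, and $\beta^*$ is conservative. So the unit is invertible.
\end{proof}

\subsection{Torsion $\h$-motives}

In this subsection, $S$ is noetherian.

\begin{cor}\label{cor:suslin}
For a presheaf with traces $F$, the sheafification of $C_*F$ is the $\Aff^1$-localization of the sheafification of $F$. In particular, $M(X)=C_*R(X)$. If $X$ is separated, the stalks of $M(X)$ are also computed by the Suslin complex of the presheaf $c(-,X)\otimes R$ of finite correspondences to $X$.
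\end{cor}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:localrigid} and Theorem~\ref{thm:main}. For the last one, the $\h$-sheafification of $c(-,X)\otimes R$ is $R(X)$, by a theorem of Suslin and Voevodsky \cite{SV00}; see \cite[Prop.~5.5.2]{CD16}.
\end{proof}

\begin{cor}\label{cor:equiv}
There are equivalences of symmetric monoidal triangulated categories
$$\Der(S_\val,R)\xrightarrow{\ \beta^*\ }\uDMe_\h(S,R)\xrightarrow{\ \Sigma^\infty\ }\uDM_\h(S,R)\,.$$
The functor $\alpha^*$ identifies $\Der(S_\et,R)$ with the subcategory $\DM_\h(S,R)$.
\end{cor}

\begin{proof}
The first equivalence restates Theorem~\ref{thm:main}.

Let $f:X\to S$ be smooth and separated, of dimension $d$. On small \'etale sites, $f^*$ has the left adjoint $f_\sharp=\derR f_!(d)[2d]$, which commutes with base change. The unit of adjunction gives a map of rigid complexes $M(X)\to\alpha^*f_\sharp R$. We show that it is invertible at each $\h$-point $W$ of finite rank.

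Let $k$ be the residue field of $W$. For both complexes, the map from the stalk at $W$ to the stalk at $k$ is invertible. This is clear for the target. For $M(X)$, Theorem~\ref{thm:nearby} identifies the image of this map under $\derR\Hom_R(-,N)$ with
$$\derR\Gamma_\et(X_k,N)\to\derR\Gamma_\et(X_k,\derR\psi N)\,,$$
which is invertible by smooth base change. So we may assume that $W=k$. After applying $\derR\Hom_R(-,N)$, our map is then the adjunction isomorphism.

For $X=\PP^1_S$, this shows that the Tate object is $\mu_n\otimes R$. It is $\otimes$-invertible, whence the second equivalence. Moreover $\alpha^*$ is fully faithful by $\h$-descent \cite[Prop.~5.3.3]{CD16}. Its image is generated by the \'etale $S$-schemes, and contains the twisted motives of all smooth ones.
\end{proof}

\begin{num}\label{num:AS}
Suppose that $R$ is killed by a power of a prime $p$, which need not be invertible on $S$. Restriction to $S[1/p]$ is an equivalence on $\uDMe_\h$, $\uDM_\h$ and $\DM_\h$, by the Artin--Schreier argument of \cite[Prop.~A.3.4]{CD16}. Hence
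$$\uDM_\h(S,R)\simeq\Der(S[1/p]_\val,R)\,.$$
Decomposing into primary parts, this describes $\uDM_\h(S,R)$ for every ring $R$ of positive characteristic and every noetherian scheme $S$.
\end{num}

\section{Arbitrary coefficients}\label{sec5}

\textbf{In this section, $R$ is any commutative ring, and $S$ is any noetherian scheme of finite dimension.}

\subsection{Generators}

We call an integral $S$-scheme of finite type \emph{generically finite} if its function field is finite over the residue field of the image of its generic point.

\begin{thm}\label{thm:generators}
The category $\uDMe_\h(S,R)$ is generated, as a localizing subcategory, by the motives of the schemes which are smooth over a generically finite $S$-scheme. The category $\uDM_\h(S,R)$ is generated by their Tate twists.
\end{thm}

\begin{proof}
Let $K$ be an $\Aff^1$-local complex whose cohomology vanishes on all these schemes. We must show that $K=0$, and we may forget the action of $R$.

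\emph{First step: torsion.} An $\h$-point which equals its algebraic part is a limit of generically finite schemes. So $K$ has zero stalk there. For a prime $\ell$, Corollary~\ref{cor:localrigid} then shows that $K/\ell$ vanishes over $S[1/\ell]$. Hence $K/\ell=0$ by \ref{num:AS}, and $K$ is $\QQ$-linear.

\emph{Second step: reduction to nodal curves.} For $X$ of finite type over $S$, let $K_X$ be the derived restriction of $K$ to the smooth-\'etale site of $X$. For $X$ integral, let $S'$ be the reduced closure of its image, let $r$ be its transcendence degree over $S'$, and put $d(X)=\dim S'+r$. In general, let $d(X)$ be the maximum over the irreducible components. By the dimension inequality, $d$ is strictly smaller on nowhere dense closed subschemes. We prove that $K_X=0$ by induction on $d(X)$.

We use descent for abstract blow-up squares. It allows us to assume that $X$ is integral. Together with the induction hypothesis, it also gives $K_X\simeq\derR\pi_*K_{\tilde X}$ for every modification $\pi:\tilde X\to X$.

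We may replace $X$ by an alteration $X'$. Indeed, by flattening \cite[I, 5.2.2]{RG71}, there are modifications $\tilde X\to X$ and $\tilde X'\to X'$ with $\tilde X'\to\tilde X$ finite, flat and surjective. For $Y$ smooth over $X$, the trace of \ref{num:traces} gives an injection
$$H^*_\h(Y,K)=H^*_\h(Y_{\tilde X},K)\hookrightarrow H^*_\h(Y_{\tilde X'},K)=H^*_\h(Y_{X'},K)\,.$$

If $r=0$, then $K_X=0$ by hypothesis. Otherwise we may take $X$ affine, and choose a dominant map $X\to\Aff^{r-1}_{S'}$. After finite extensions of the source and the target, its generic fibre becomes a smooth and geometrically connected curve. We flatten and apply \ref{num:temkin}. We are reduced to the case where $X$ is a nodal curve over a scheme $T$ with $d(T)<d(X)$.

\emph{Third step: nodes.} The vanishing of $K_X$ is local for the \'etale topology. So we may assume that $X=\{uv=a\}\subset\Aff^2_T$ for some $a\in\cO(T)$. This is an open subscheme of
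$$\bar X=\{uv_0=av_1\}\subset\Aff^1_T\times\PP^1\,.$$
The projection $\pi:\bar X\to\Aff^1_T$ is an isomorphism outside $Z=\{u=a=0\}$, and $\pi^{-1}(Z)=\PP^1_Z$. By induction, $K_T$ and $K_Z$ vanish. Hence $K_Y=0$ for $Y=\Aff^1_T$, $Z$ and $\PP^1_Z$, and descent gives $\derR\pi_*K_{\bar X}=0$.

The scheme $\bar X$ is smooth over $T$ outside $\Sigma=\{u=a=v_0=0\}$. So $K_{\bar X}$ vanishes outside $\Sigma$. The localization theorem for $\Aff^1$-local complexes on smooth-\'etale sites (\cite[4.5.44]{Ayo07}, \cite[Th.~2.3.6]{CD16}) shows that $K_{\bar X}=i_*L$, where $i$ is the inclusion of $\Sigma$. Now $\pi i$ is a closed immersion and $(\pi i)_*L=0$. By localization again, $L=0$.
\end{proof}

\subsection{The motive of a subscheme}

\begin{num}
We recall some results of \cite[\S\S5.1 and 5.6]{CD16}. In $\uDM_\h$, the functor $f^*$ has a left adjoint $f_\sharp$ for every $f$ of finite type, with base change and projection formulas. The inclusion of $\DM_\h$ has a right adjoint $\nu^*$, which commutes with twists, with $f_*$, and with $f^*$ for $f$ smooth. The categories $\DM_\h$ have the six operations, Chern classes with the additive formal group law, and absolute purity.
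\end{num}

\begin{prop}\label{prop:sub}
Let $Z\subset S$ be closed, with complementary open immersion $j$, and let $O\subset S$ be open. Let $A$ be the cone of $M(Z)\to\un$ in $\uDM_\h(S,R)$.
\begin{enumerate}
\item[(a)] The map $A\to j_*j^*A=j_*\un$ is invertible.
\item[(b)] The restriction of $\nu^*M(Z\cap O)$ to $S-O$ is zero.
\end{enumerate}
\end{prop}

The rational case of (a) starts from a computation in weight one.

\begin{lm}\label{lm:units}
Suppose that $Z$ is defined by one function $a$. The map of $\h$-sheaves
$$\cO^\times\otimes(\QQ/\QQ_Z)\to\cO[1/a]^\times\otimes\QQ$$
is an $\Aff^1$-equivalence.
\end{lm}

\begin{proof}
This map is injective with cokernel $\Gamma\otimes\QQ$. Here the stalk of $\Gamma$ at $V$ is $V[1/a]^\times/V^\times$ if $a\ne0$ in $V$, and is zero otherwise.

Let $\Gamma_m$ be the sheaf of sets associated with the presheaf of finitely generated $\cO$-submodules $J\subset\cO[1/a]$ such that $a^m\cO\subset J\subset a^{-m}\cO$. Looking at stalks, we see that $\Gamma=\varinjlim\Gamma_m$. The map
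$$\Aff^1\times\Gamma_m\to\Gamma_m,\qquad(x,J)\mapsto xJ+a^m\cO$$
is a homotopy from a constant map to the identity. Hence $\QQ(\Gamma^r)\to\QQ$ is an $\Aff^1$-equivalence for every $r$.

The Eilenberg--Mac\,Lane simplicial sheaf $K(\Gamma,q)$ has terms of the form $\Gamma^r$. Its reduced rational chain complex is therefore $\Aff^1$-equivalent to zero. The colimit over $q$ of these complexes, shifted by $-q$, is $\Gamma\otimes\QQ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sub}]
\emph{First step: reductions.} We may forget the action of $R$, and check both assertions modulo each prime $\ell$ and after tensoring with $\QQ$. The functors involved commute with these operations \cite[\S5.4]{CD16}.

Modulo $\ell$, we may invert $\ell$ on $S$ by \ref{num:AS}, and the coefficients form an extension of shifts of $\ZZ/\ell\ZZ$-modules. By Corollary~\ref{cor:equiv}, assertion (a) is then \eqref{eq:jstar}, and (b) is the first part of Lemma~\ref{lm:etale}.

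With rational coefficients, the motives of schemes are compact generators of $\uDM_\h$, and morphisms out of them commute with limits of base schemes; see the proof of \cite[Prop.~5.2.5]{CD16}. So we may assume that $R=\QQ$. The assertions are local on $S$. Suppose that $S$ is the limit of affine schemes $S_\lambda$ over which $Z$ and $O$ are defined. Then $j_*\un$ and $\nu^*M(Z\cap O)$ are the homotopy colimits of the pullbacks of their analogues over the $S_\lambda$. We may thus assume that $S$ is affine of finite type over $\ZZ$.

\emph{Second step: the big \'etale site.} Let $\cE$ be the stable $\infty$-category defined like $\uDM_\h(S,\QQ)$, but with the \'etale topology on $\mathscr S_S$. For $T$ in $\mathscr S_S$, restriction to smooth $T$-schemes preserves stable $\Aff^1$-equivalences. It gives a functor $K\mapsto K_T$ from $\cE$ to the category of rational \'etale motives over $T$ without transfers, which is $\DM_\h(T,\QQ)$ \cite[Cor.~5.5.7]{CD16}. This functor is symmetric monoidal, and commutes with colimits and with direct images.

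The category $\uDM_\h(S,\QQ)$ is the full subcategory of objects of $\cE$ which satisfy $\h$-descent. On it, $\nu^*K=K_S$. We write $L$ for the localization functor, which is symmetric monoidal. The unit of $\cE$ satisfies $\h$-descent \cite[Th.~14.3.4]{CD19}, and hence so does $j_*\un$.

\emph{Third step: proof of (a).} The Mayer--Vietoris triangles for closed and for open covers reduce us to the case where $Z$ is defined by one function $a$. In $\cE$, put
$$G=\Sigma^\infty(\cO^\times\otimes\QQ)(-1)[-1],\qquad G'=\Sigma^\infty(\cO[1/a]^\times\otimes\QQ)(-1)[-1]\,.$$
The tautological unit on $\GG$ gives a map $\un\to G$, which $L$ inverts \cite[Th.~4.2.5]{Voe96}. So we have a retraction $G\to LG\simeq\un$. Form the pushout of commutative algebras
$$B=\Sym(G')\otimes_{\Sym(G)}\un\,.$$
It has an increasing filtration whose graded pieces are the symmetric powers of the cone of $G\to G'$. We have $j^*B=\un$. Over $Z$, the object $G'$ vanishes, so that $1=0$ in $B$ and $B$ vanishes too. Hence $LB\simeq LB\otimes A$. By Lemma~\ref{lm:units}, $LG\otimes A\to LG'\otimes A$ is invertible. Therefore $LB\simeq A$.

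It remains to show that $L$ inverts the map $B\to j_*j^*B=j_*\un$. Consider the affine schemes $T$ on which $a=0$, and the regular affine schemes $T$ on which the zero set of $a$ is a strict normal crossings divisor, with components $D_k=\{t_k=0\}$. By \cite[Th.~4.1 and 8.2]{dJ96}, these are cofinal among the neighbourhoods of any $\h$-point. So it suffices to prove that $B_T\simeq j_*\un_T$ for such $T$. If $a=0$, both sides vanish.

In the other case, let $i_k$ be the inclusion of $D_k$ and $j_k$ that of its complement. On smooth $T$-schemes, $\cO[1/a]^\times$ is the pushout under $\cO^\times$ of the sheaves $\cO[1/t_k]^\times$. Hence $B_T=\bigotimes_kB_k$, where $B_k$ is defined with $t_k$ in place of $a$. We have $\cO[1/t_k]^\times/\cO^\times=i_{k*}\ZZ$. So the graded pieces of $B_k$ are the symmetric powers of $i_{k*}\un(-1)[-1]$, which vanish in degrees $\ge2$. Modulo $\un$, the map $B_k\to j_{k*}\un$ is thus a map
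$$i_{k*}\un(-1)[-1]\to i_{k*}i_k^!\un[1]\,.$$
By construction, it is the boundary of the class of the unit $t_k$. Up to sign, this is the fundamental class of $D_k$. It is invertible by absolute purity, and so $B_k\simeq j_{k*}\un$.

Fix $k$. The tensor product of the other $B_l$ is an iterated extension of twists and shifts of objects $i_{I*}\un$, where $i_I$ is the inclusion of an intersection $D_I$ of components other than $D_k$. Absolute purity for $D_k\subset T$ and for $D_k\cap D_I\subset D_I$ shows that the formation of $j_{k*}\un$ commutes with $i_I^*$. Hence $i_k^!(j_{k*}\un\otimes i_{I*}\un)=0$. So $i_k^!B_T=0$ for all $k$, which means that $B_T\simeq j_*\un_T$.

\emph{Fourth step: proof of (b).} Let $K$ be the fibre of $\un\to j_*\un$ in $\cE$. It satisfies $\h$-descent, and it is $M(Z)$ by (a). Let $K'$ be the tensor product in $\cE$ of $K$ with the object represented by $O$. Then $LK'=M(Z\cap O)$, and $K'_T=u_!u^*K_T$, where $u$ is the base change of the inclusion of $O$.

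We use the criterion of \cite[\S3.3]{CD19}. Over quasi-excellent schemes, a $\QQ$-linear object with \'etale descent has $\h$-descent if and only if it turns abstract blow-up squares, and pseudo-Galois qfh-distinguished squares after taking invariants, into homotopy cartesian squares. These conditions only involve direct images along proper maps and direct summands. The functor $u_!u^*$ commutes with both. Hence $K'$ satisfies $\h$-descent, and $\nu^*M(Z\cap O)=u_!u^*K_S$.
\end{proof}

\subsection{Morphisms of $\h$-motives}

We write $\langle d\rangle$ for $(d)[2d]$. The next proof is the usual way of deducing Poincar\'e duality from a class supported on the diagonal; see \cite{Zav23}.

\begin{prop}\label{prop:duality}
Let $p:P=\PP^d_S\to S$. On $\uDM_\h(P,R)$, there is an isomorphism of functors $p_\sharp\simeq p_*\langle d\rangle$.
\end{prop}

\begin{proof}
Let $q_1,q_2:P\times_SP\to P$ be the projections and $\Delta$ the diagonal. Let $\xi$ be the hyperplane class, and put $\xi_r=q_r^*\xi$. The powers of $\xi$ give an isomorphism $p_\sharp\un\simeq\bigoplus_{i=0}^d\un\langle i\rangle$. Let $\eta:\un\langle d\rangle\to p_\sharp\un$ be the inclusion of the last summand.

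The class $\sum_i\xi_1^i\xi_2^{d-i}$ is the top Chern class of $q_1^*\cO(1)\otimes q_2^*\mathcal Q$, where $\mathcal Q$ is the universal quotient bundle. This bundle has a section which vanishes only on the diagonal, so the class is zero on the complement. By Proposition~\ref{prop:sub}(a), it lifts to a map
$$\epsilon:\un\to\Delta_\sharp\un\langle d\rangle\,.$$
For $r=1,2$, consider the composite
$$e_r:\un_P\langle d\rangle\xrightarrow{p^*\eta}q_{r\sharp}\un\xrightarrow{q_{r\sharp}\epsilon}q_{r\sharp}\Delta_\sharp\un\langle d\rangle=\un_P\langle d\rangle\,.$$
It is the coefficient of $\xi_{3-r}^d$ in our class, so it is the identity.

For $N$ over $S$ and $K$ over $P$, define natural maps
\begin{align*}
u_N&:N\langle d\rangle\xrightarrow{\eta}N\otimes p_\sharp\un\simeq p_\sharp p^*N\,,\\
c_K&:p^*p_\sharp K\simeq q_{1\sharp}q_2^*K\xrightarrow{\epsilon}q_{1\sharp}(q_2^*K\otimes\Delta_\sharp\un)\langle d\rangle\simeq K\langle d\rangle\,.
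\end{align*}
The projection formula for $q_1$ identifies $c_{p^*N}\circ p^*u_N$ with $p^*N\otimes e_1$. The equality $pq_1=pq_2$ and the projection formula for $q_2$ identify $p_\sharp c_K\circ u_{p_\sharp K}$ with $p_\sharp(K\otimes e_2)$. Both are identities. So $p_\sharp\langle-d\rangle$ is right adjoint to $p^*$.
\end{proof}

\begin{thm}\label{thm:hom}
Let $f:X\to S$ be quasi-projective. Then $\nu^*M(X)\simeq f_!f^!\un$ in $\DM_\h(S,R)$. For any $T$ of finite type over $S$ and any integers $m,q$, there is an isomorphism
$$\Hom_{\uDM_\h(S,R)}\big(M(T),M(X)(m)[q]\big)\simeq\Hom_{\DM_\h(T,R)}\big(\un,f_{T!}f_T^!\un(m)[q]\big)\,.$$
If $R$ is killed by an integer which is invertible on $S$, this group is $H^q_\et(T,\derR f_{T!}f_T^!R(m))$.
\end{thm}

\begin{proof}
Write $f=pk$, with $k:X\to P=\PP^d_S$ an immersion. Factor $k$ as a closed immersion $i:X\to O$ followed by an open immersion. By Proposition~\ref{prop:sub}(a), the restriction of $\nu^*k_\sharp\un$ to $O$ is $i_*i^!\un$. By Proposition~\ref{prop:sub}(b), its restriction to $P-O$ is zero. Hence $\nu^*k_\sharp\un\simeq k_!k^!\un$. Proposition~\ref{prop:duality} now gives
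$$\nu^*M(X)=\nu^*p_\sharp k_\sharp\un\simeq p_*\nu^*k_\sharp\un\langle d\rangle\simeq p_!k_!k^!p^!\un=f_!f^!\un\,.$$
The second assertion follows by adjunction from the first one for $f_T$. The last one follows because the equivalence $\Der(T_\et,R)\simeq\DM_\h(T,R)$ respects the six operations \cite[Cor.~5.5.4]{CD16}.
\end{proof}

\end{document}
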